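\documentclass[12pt,a4paper]{article}
\usepackage{amsfonts,amssymb,amsthm,amsmath}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theo}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\Gamma}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\reach}{\operatorname{reach}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
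\newcommand{\LL}{\mathbb{L}}

\begin{document}

\title{Mean curvature flow with triple junctions from Reifenberg flat data,
and the role of the mobilities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove local well-posedness of mean curvature flow with triple junctions, in every dimension
and for all surface tensions and mobilities, for initial clusters which are only flat in the
sense of Reifenberg. Such clusters need not have tangent planes or finite area. The flow is
smooth for positive times, unique in a scale invariant class, and H\"older continuous in the
data with respect to the Hausdorff distance. We also determine when the angle condition on the
data can be given up: the problem stays well-posed for all positive initial angles if and only
if the three mobilities are equal. For any other mobilities there is a smooth compact cluster
from which a continuum of flows emanates.
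\end{abstract}

\noindent{\bf Key words:} Mean curvature flow, triple junctions, Reifenberg flat sets,
self-similar solutions, non-uniqueness.

\noindent{\bf AMS-Classification:} 53E10, 35K55, 35R35, 35A02.

\section{Introduction}\label{sec:intro}

Very little regularity is needed to start the mean curvature flow $V=H$ of a single closed
hypersurface in $\R^{n+1}$. Ecker and Huisken \cite{EH} treated Lipschitz hypersurfaces.
Hershkovits \cite{Her} showed that it suffices for the initial set to be close to some
hyperplane at every point and every small scale. This condition, due to Reifenberg \cite{Rei},
admits fractals.

For surface clusters there is no comparison principle, and the known results ask for much more.
We study three hypersurfaces $\G^1(t),\G^2(t),\G^3(t)\subset\R^{n+1}$, $n\ge1$, which separate
three phases, have a common boundary $\Sigma(t)$, and satisfy
\begin{equation}\label{flow}
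V^i=\beta_iH^i\ \text{ on }\G^i(t),\qquad
\gamma_1\tau^1+\gamma_2\tau^2+\gamma_3\tau^3=0\ \text{ on }\Sigma(t).
\end{equation}
Here $V^i$, $H^i$ and $\tau^i$ are the normal velocity, the mean curvature and the inner
conormal. The mobilities $\beta_i$ are positive, and the surface tensions $\gamma_i>0$ satisfy
the strict triangle inequalities. The second condition in \eqref{flow} says that the phases
have the opening angles $\theta=(\theta_1,\theta_2,\theta_3)\in(0,\pi)^3$ of Young's law.

For curves, local existence goes back to Bronsard and Reitich \cite{BR}; see G\"o\ss wein,
Menzel and Pluda \cite{GMP} for Sobolev data. After work of Freire \cite{Fre} on graphs, Depner,
Garcke and Kohsaka \cite{DGK} solved \eqref{flow} in all dimensions. They assume that the initial
cluster is of class $C^{2+\alpha}$, has the angles $\theta$, and satisfies
$\sum_i\gamma_i\beta_iH^i=0$ at the junction. For equal tensions and mobilities, Schulze and
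White \cite{SW} proved existence for smooth clusters with $120^\circ$ angles without the last
condition, in any codimension. Weak--strong uniqueness was shown by Fischer, Hensel, Laux and
Simon \cite{FHLS} for networks and by Hensel and Laux \cite{HL} for double bubbles. Kim and
Tonegawa \cite{KT} construct Brakke flows from rectifiable data.

For networks of curves with equal tensions and mobilities, the angle condition on the data was
removed by Ilmanen, Neves and Schulze \cite{INS} and by Lira, Mazzeo, Pluda and S\'aez
\cite{LMPS}, see also \cite{SW}. The first two papers use the self-similarly expanding networks
of Schn\"urer and Schulze \cite{SS} and of Mazzeo and S\'aez \cite{MS}.

We assume no differentiability of the data. We only require that in every small ball the three
phases are close to three wedges. The wedges may depend on the ball, and their common edge need
not meet it. David, De Pauw and Toro \cite{DDT} studied sets with a property of this kind. Our
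results are as follows; the precise statements are Theorems \ref{thm:exist}, \ref{thm:stable}
and \ref{thm:nonunique} and Corollary \ref{cor:C1}.

\bigskip\noindent\textbf{Main result.}
{\itshape Let the dimension and the surface tensions be arbitrary.
\begin{itemize}
\item[(a)] Let the mobilities be arbitrary. Suppose that in each ball of radius $r\le R$ a
compact cluster is $\eps r$-close to three wedges with the angles $\theta$, where $\eps$ is
small. Then \eqref{flow} has a smooth solution on $(0,\eps R^2]$ with this initial datum. It is
unique among solutions whose geometry is controlled at the scale $\sqrt t$. It depends H\"older
continuously on the datum in the Hausdorff distance, with an exponent that tends to $1$ as
$\eps\to0$.
\item[(b)] If $\beta_1=\beta_2=\beta_3$, the same holds when the wedges have arbitrary angles
bounded away from zero, which may vary with the point and the scale. For uniqueness we then
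also require that the normals vary slowly along the junction.
\item[(c)] If the mobilities are not all equal, then (b) is false. There is a compact $C^\infty$
cluster with a continuum of solutions in the uniqueness class of (b).
\end{itemize}}

The sheets in (a) and (b) may have Hausdorff dimension larger than $n$. To our knowledge, the
existence for such data and the non-uniqueness (c) are new even for curves. We make no claim
about uniqueness among weak solutions.

We outline the proof. At time $t$ and at the scale $\sqrt t$ the solution should resemble the
self-similar flow out of the wedges that approximate the datum at this scale. We glue these
flows in space-time, in the manner of Reifenberg, and correct the result by one contraction
argument in scale invariant H\"older spaces. No initial value problem is solved at $t=0$, so no
compatibility conditions arise. The idea of matching time and scale in this way is taken from
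\cite{Her}. In place of the comparison principle we use the linear stability of the self-similar
flows. After division by a Gaussian, the linearization around them is a symmetric negative
operator plus a single boundary term, see \eqref{form}. This term vanishes for flat wedges and
for equal mobilities. For all other mobilities it creates an unstable eigenvalue at suitable
angles. That an unstable self-similar solution leads to non-uniqueness is a mechanism known from
the work of Jia and \v Sver\'ak \cite{JS} and of Albritton, Bru\'e and Colombo \cite{ABC} on the
Navier--Stokes equations.

\section{PDE formulation}\label{sec:pde}

\subsection{Partitions and the flatness condition}

Throughout, $(i,j,k)$ is a cyclic permutation of $(1,2,3)$, and sequences are indexed by $m$.
A \emph{partition} is a triple $\Om=(\Om^1,\Om^2,\Om^3)$ of closed sets, the phases, which cover
$\R^{n+1}$. Its \emph{sheets} are the sets $\G^i=\Om^j\cap\Om^k$. We call $\Om$ \emph{compact}
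if its sheets are compact. With the Hausdorff distance $d_H$ we put
\[
d(\Om,\tilde\Om)=\max_i\max\bigl\{d_H(\Om^i,\tilde\Om^i),\,d_H(\G^i,\tilde\G^i)\bigr\}.
\]
We write $\Om_m\to\Om$ for local Hausdorff convergence of all phases and sheets.

A partition is \emph{of class $C^l$} if the phases are the closures of disjoint open sets and the
sheets are properly embedded $C^l$ hypersurfaces with the common boundary
$\Sigma=\bigcap_i\Om^i$, along which the three conormals are distinct. The normal $N^i$ of $\G^i$
points from $\Om^j$ to $\Om^k$, and $A^i$ is the second fundamental form. At each point of
$\Sigma$ the opening angles of the phases form an element of
\[
\cA=\{\Theta\in(0,2\pi)^3\mid\Theta_1+\Theta_2+\Theta_3=2\pi\}.
\]

A \emph{wedge partition} is an isometric image of the product of $\R^{n-1}$ with a partition of
$\R^2$ into three sectors. Its sheets are called faces and its junction is called the spine. For
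compact $K\subset\cA$ let $\cW_K$ consist of the wedge partitions with angles in $K$ and of the
\emph{degenerate} partitions, whose non-empty phases are two complementary half-spaces or the
whole space. The set $\cW_K$ is sequentially compact.

\begin{defi}\label{def:flat}
A partition $\Om$ is \emph{$(\eps,R,K)$-flat} if for all $x\in\R^{n+1}$ and $0<r\le R$ there is
$W\in\cW_K$ with
\[
\dist(z,W^i)\le\eps r\qquad\text{for all }z\in\Om^i\cap B_r(x),\ i=1,2,3.
\]
\end{defi}

A compact $C^1$ partition with angles in $K$ is $(\eps,R,K)$-flat for every $\eps>0$ and some
$R=R(\eps)$, because its tangent planes and conormals are uniformly continuous. Away from the
junction, Definition \ref{def:flat} is the two-sided Reifenberg condition. Hence the sheets may
contain snowflake surfaces as in \cite{Her}.

\begin{lemma}\label{lem:flat}
Let $W_m\to W$ in $\cW_K$, and let $\Om_m$ be partitions with
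$\sup_{\Om^i_m\cap B}\dist(\cdot,W^i_m)\to0$ for every ball $B$ and every $i$. Then $\Om_m\to W$.
In particular, if $\eps_m\to0$, every sequence of $(\eps_m,\eps_m^{-1/2},K)$-flat partitions has
a subsequence which converges to an element of $\cW_K$.
\end{lemma}

\begin{proof}
A compact set disjoint from $W^i$ is eventually disjoint from $\Om^i_m$. Since the phases cover
$\R^{n+1}$, each interior point of $W^i$ eventually lies in $\Om^i_m$. A short segment which
crosses the interior of the face $W^j\cap W^k$ is eventually covered by $\Om^j_m$ and $\Om^k_m$
and meets both. Being connected, it meets $\G^i_m$.
\end{proof}

\subsection{Parametrization of surface clusters}

Let $\bar\Om(t)$ be a smoothly evolving partition with angles close to $\theta$. On
$\bar\Sigma(t)$ there are unique functions $\bar\gamma_i>0$ with $\sum\bar\gamma_i\bar N^i=0$ and
$\sum\bar\gamma_i=\sum\gamma_i$. For $u\in\R^3$ let $v(u)$ be the vector normal to $\bar\Sigma$
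with $\la v(u),\bar N^i\ra=u^i$ for $i=1,2$. This identity also holds for $i=3$ exactly when
\begin{equation}\label{constraint}
\bar\gamma_1u^1+\bar\gamma_2u^2+\bar\gamma_3u^3=0.
\end{equation}
Put $(\cT u)^i=\la v(u),\bar\tau^i\ra$. Near its boundary we describe each sheet by the geodesic
distance $s$ to $\bar\Sigma(t)$ and the foot point $y\in\bar\Sigma(t)$. In this collar three
functions $u^i$ on the three sheets form one function $u(y,s,t)\in\R^3$. We define
\begin{equation}\label{graph}
X^i_u(x,t)=x+u^i\bar N^i+\chi\bigl(s/\sqrt t\,\bigr)\,(\cT u(y,s,t))^i\,\partial_s,
\qquad x\in\bar\G^i(t),
\end{equation}
where $\chi$ is a fixed cut-off function with small support which equals $1$ near $0$. If
\eqref{constraint} holds on $\bar\Sigma$, the three maps agree there. For small $u$ their images
then are the sheets of a partition, the \emph{graph of $u$}. This is the parametrization of
\cite{DGK}, except that we evaluate $\cT u$ at $(y,s)$ instead of $(y,0)$. In this way all
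equations are local in the collar.

A \emph{deformation} of $\bar\Om$ is given by maps $\mathrm{id}+h^i(\cdot,t)$ on the sheets, with
$h^i$ small in $C^1$ and $h^1=h^2=h^3$ on $\bar\Sigma$. Phases and normals are carried along. A
sequence \emph{converges smoothly} to $\bar\Om$ if on each compact subset of space-time it
eventually consists of deformations with $h^i\to0$ in $C^\infty$.

\begin{lemma}\label{lem:graph}
A deformation which is sufficiently small in $C^l$, $l\ge2$, is the graph of a unique small
function $u$ satisfying \eqref{constraint} on $\bar\Sigma$, and $u$ is small in $C^l$. The
statement is local, and it is uniform under bounds on the geometry of $\bar\Om$.
\end{lemma}

\begin{proof}
Extend the deformed sheets slightly beyond their boundary, and let $\tilde d^{\,i}$ be the signed
distance functions. We solve $\tilde d^{\,i}(X^i_u)=0$ pointwise for $u$. In the collar these are
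three equations for $u(y,s,t)\in\R^3$. Since $\nabla\tilde d^{\,i}$ is close to
$\bar N^i\perp\partial_s$, their Jacobian is close to the identity, and the implicit function
theorem applies. The normal plane of $\bar\Sigma$ at $y$ meets the deformed junction in exactly
one nearby point $y+v$. By uniqueness $u^i(y,0,t)=\la v,\bar N^i\ra$, so \eqref{constraint} holds
and $X^i_u$ maps junction to junction. As it is $C^1$-close to the identity, it parametrizes the
deformed sheet. In particular $u$ does not depend on the extension.
\end{proof}

\subsection{The class of solutions}

A \emph{solution} on $(0,T]$ is a smoothly evolving compact partition which satisfies
\eqref{flow}. It has the \emph{initial datum} $\Om_0$ if $d(\Om(t),\Om_0)\to0$ as $t\to0$. Recall
that a closed set $Z$ has reach at least $r$ if every point at distance less than $r$ from $Z$
has a unique nearest point in $Z$. By \cite[Theorem 4.18]{Fed} this is equivalent to
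\begin{equation}\label{federer}
\dist\bigl(z-x,\operatorname{Tan}(Z,x)\bigr)\le\frac{|z-x|^2}{2r}\qquad\text{for all }x,z\in Z.
\end{equation}
We use the scale invariant conditions
\begin{gather}
\reach\G^i(t)\ge\sqrt t/M,\qquad\reach\Sigma(t)\ge\sqrt t/M,\tag{R$_M$}\\
|D_eN^i|\le\delta/\sqrt t\quad\text{for all unit vectors $e$ tangent to }\Sigma(t),\tag{T$_\delta$}
\end{gather}
for all $t$ and $i$. The second one is void if $n=1$.

\begin{lemma}\label{lem:compact}
Let three properly embedded sheets with a common boundary satisfy \eqref{flow} and
{\rm(R$_M$)}. Then all derivatives of their second fundamental forms obey scale invariant bounds.
Every sequence of such flows on $(0,1]$ has a subsequence whose sheets converge smoothly to a flow
of the same kind, in which different sheets may touch. A solution with {\rm(R$_M$)} and initial
datum $\Om_0$ satisfies
\begin{equation}\label{speed}
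d(\Om(t),\Om_0)\le CM\sqrt t.
\end{equation}
\end{lemma}

\begin{proof}
We have $|A^i|\le CM/\sqrt t$. This bounds the $V^i$, and also the normal velocity $v$ of the
junction, because $\la v,N^i\ra=V^i$. Integration in time gives \eqref{speed}.

Away from the junction, \eqref{federer} shows that each sheet is locally a single graph, and
interior estimates apply. At a junction point $(x_0,t_0)$ we dilate so that all reaches are at
least a large constant $L$ during $[t_0-4,t_0]$. By \eqref{federer} and the bound on the
velocities, the sheets are then $O(1/L)$-close in $C^2$ to one static wedge partition with angles
$\theta$ in $B_2(x_0)$. Lemma \ref{lem:graph}, with $\chi\equiv1$, gives a smooth function $u$ on
a half cylinder with $|u|+|Du|+|D^2u|\le C/L$. Problem \eqref{flow} becomes
\[
\partial_tu^i-\beta_i\Delta u^i=\mathfrak a^i(Du)D^2u,\qquad
\sum_i\gamma_iu^i=0,\quad\partial_su^i-\partial_su^j=\mathfrak b^{ij}(Du)\ \text{ at }s=0,
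\]
with smooth functions satisfying $\mathfrak a^i(0)=0$, $\mathfrak b^{ij}(0)=0$ and
$D\mathfrak b^{ij}(0)=0$. In particular $\partial_tu$ is bounded, so $Du$ is bounded in
$C^{\alpha,\alpha/2}$. The linear system on the left fulfills the Lopatinskii--Shapiro condition
\cite[Lemma 4.2]{DGK}. On half cylinders $Q_\rho$ with $\rho<\rho'\le1$ the local Schauder estimate
\cite[Theorem 4.11]{Sol} therefore gives, for the highest order seminorm,
\[
[u]_{2+\alpha;Q_\rho}\le CL^{-1}[u]_{2+\alpha;Q_{\rho'}}+C(\rho'-\rho)^{-C}.
\]
For large $L$ the usual iteration in $\rho$ absorbs the first term on the right. Difference
quotients give the higher derivatives, and the Arzel\`a--Ascoli theorem gives compactness.
\end{proof}

\section{Linearization}\label{sec:lin}

Let $\cF(u)$ consist of the functions $V^i-\beta_iH^i$ and the angle defects
$\Theta_3-\theta_3$, $\Theta_1-\theta_1$ of the graph of $u$, pulled back by $X_u$. The graph
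solves \eqref{flow} if and only if $\cF(u)=0$. Denote the normal time derivative by $D_t$. The
variation formulas in \cite[Section 3]{DGK} show that $\LL=D\cF(0)$ has the components
\begin{gather}
D_tu^i-\beta_i(\Delta+|\bar A^i|^2)u^i+\chi\,(\cT u)^i\,\partial_s(\bar V^i-\beta_i\bar H^i)
\quad\text{on }\bar\G^i,\label{Lint}\\
B^2u-B^1u,\quad B^3u-B^2u\quad\text{on }\bar\Sigma,\qquad
B^iu:=\partial_su^i+\bar A^i(\bar\tau^i,\bar\tau^i)(\cT u)^i.\label{Lbd}
\end{gather}
Here $B^iu$ is the infinitesimal rotation of the $i$th sheet about the junction. We now compute
$\LL$ on self-similar solutions.

\medskip\noindent{\bf Expanding triods:}
For a plane curve $x(s)$, $s\ge0$, parametrized by arc length, let $\tau=(\cos\phi,\sin\phi)$ be
the tangent, $N=(-\sin\phi,\cos\phi)$ the normal and $\kappa=\phi'$ the curvature. Put
$\xi=\la x,\tau\ra$ and $\eta=\la x,N\ra$. The curves $\sqrt t\,x$ move by $V=\beta\kappa$ if and
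only if $2\beta\kappa=\eta$, that is,
\begin{equation}\label{ode}
\xi'=1+\frac{\eta^2}{2\beta},\qquad\eta'=-\frac{\xi\eta}{2\beta},\qquad\phi'=\frac{\eta}{2\beta}.
\end{equation}
We call such a curve a \emph{branch} and set
\[
G(s)=\exp\Bigl(-\frac{|x(s)|^2-|x(0)|^2}{4\beta}\Bigr),\qquad\text{so that}\quad
G'=-\frac{\xi}{2\beta}G,\quad\kappa=\kappa(0)G.
\]

\begin{lemma}\label{lem:branch}
A branch is embedded and satisfies $\int|\kappa|\,ds\le\pi$. It converges, with all derivatives
and at a Gaussian rate, to the ray from the origin with the angle $\omega=\lim_{s\to\infty}\phi$,
locally uniformly in $x(0)$ and $\phi(0)$. The angle $\omega$ is a $C^1$ function of these data.
If a variation through branches has $\dot\omega=0$, then $|\la\dot x,N\ra|\le C(1+s)^2G$.
\end{lemma}

\begin{proof}
Either $\eta\equiv0$, or $\eta$ has no zero and satisfies $\eta_{\phi\phi}+\eta=-2\beta/\eta$ as a
function of $\phi$. If $\phi$ covered an interval $[\phi_0,\phi_0+\pi]$, integration against
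$\sin(\phi-\phi_0)$ would give the wrong sign for $\eta(\phi_0)+\eta(\phi_0+\pi)$. So each finite
arc turns by less than $\pi$ and is a graph.

Since $\xi'\ge1$, the function $G$ has Gaussian decay, $\xi=s+O(1)$, and
$\int_s^\infty(1+s)^lG\le C_l(1+s)^lG(s)$. Together with $x=\xi\tau+\eta N$ this gives the
convergence. For a variation, \eqref{ode} yields
\[
(\dot\xi^2+2\dot\eta^2)'=-2\xi\dot\eta^2/\beta,\qquad(\dot\eta/G)'=-\kappa(0)\dot\xi.
\]
Hence $\dot\xi$ is bounded and $|\dot\eta|\le C(1+s)G$, so that $\omega$ is $C^1$. If
$\dot\omega=0$, then $|\dot\phi|\le C(1+s)G$. Finally $\la\dot x,N\ra=\dot\eta+\xi\dot\phi$.
\end{proof}

For $p\in\R^2$ let $E_p$ be the triod formed by the three branches with $\beta=\beta_i$ which
start at $p$ with the tangent angles $0$, $\theta_3$ and $\theta_3+\theta_1$. Then
$\sqrt t\,E_p\times\R^{n-1}$ solves \eqref{flow}. Its asymptotic opening angles are
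\[
\Theta(p)=(\omega^3-\omega^2,\ 2\pi+\omega^1-\omega^3,\ \omega^2-\omega^1).
\]
The triod $E_0$ consists of three rays, and $\Theta(0)=\theta$. We call $p$ \emph{admissible} if
$\Theta(p)\in\cA$ and the branches meet only at $p$.

\medskip\noindent{\bf Linearization around an expanding triod:}
We use the coordinates $(s,y,t)\mapsto(\sqrt t\,x(s),y)$ and drop the index $i$. Then
$D_t=\partial_t-\frac{\xi}{2t}\partial_s$, and the vanishing of \eqref{Lint} means
\begin{equation}\label{ueq}
t\partial_tu=\beta u_{ss}+\tfrac12\xi u_s+\beta\kappa^2u+t\beta\Delta_yu
=\bigl(\beta u_s+\tfrac12\xi u\bigr)_s-\tfrac12u+t\beta\Delta_yu.
\end{equation}
We substitute $u^i=\sqrt t\,G_iw^i$. At $s=0$, with $v=v(w(0))$,
\[
B^iu=w^i_s-\frac{\la p,\tau^i\ra\la v,N^i\ra-\la p,N^i\ra\la v,\tau^i\ra}{2\beta_i}
=w^i_s-\frac{p\wedge v}{2\beta_i}.
\]
Thus $\LL u=0$ and \eqref{constraint} are equivalent to
\begin{equation}\label{weq}
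\left\{\begin{array}{ll}
t\partial_tw^i=\beta_iG_i^{-1}(G_iw^i_s)_s-w^i+t\beta_i\Delta_yw^i,&s>0,\\[1mm]
\sum_i\gamma_iw^i=0,\qquad w^i_s-\dfrac{p\wedge v}{2\beta_i}\ \text{ is independent of }i,&s=0.
\end{array}\right.
\end{equation}

\section{Analysis of the linearized problem}\label{sec:analysis}

\subsection{The planar operator}

Let $\cH=\bigoplus_iL^2(\R_+,\gamma_i\beta_i^{-1}G_i\,ds)$, with complex scalars. Let $\cV$ be the
space of all $w\in\cH$ with $w'\in\cH$ and $\sum\gamma_iw^i(0)=0$. On $\cV$ consider the form
\begin{equation}\label{form}
\mathfrak q_p(w,\psi)=\sum_i\gamma_i\int_0^\infty(w^i)'\,\overline{(\psi^i)'}\,G_i\,ds
+\bigl(p\wedge v(w(0))\bigr)\sum_i\frac{\gamma_i}{2\beta_i}\,\overline{\psi^i(0)}.
\end{equation}
By the trace inequality $|w(0)|^2\le\epsilon\|w'\|^2+C_\epsilon\|w\|^2$, it is closed and
sectorial. Define $\cL_p$ by $(\cL_pw,\psi)_\cH=-\mathfrak q_p(w,\psi)-(w,\psi)_\cH$. Integration
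by parts shows that \eqref{weq} without the term $\Delta_y$ is the equation $t\partial_tw=\cL_pw$.

The identity $\int\frac{\xi}{2\beta}|w|^2G=|w(0)|^2+2\re\int w\overline{w'}G$, for compactly
supported $w$, and $\xi\to\infty$ show that $\cV$ embeds compactly into $\cH$. So $\cL_p$ has
compact resolvent and generates an analytic semigroup. Let $\mu(p)$ be the largest real part of
an eigenvalue of $\cL_p$. Then
\begin{equation}\label{semigroup}
\|e^{\ell\cL_p}\|\le Ce^{\sigma'\ell}\qquad(\ell\ge0)
\end{equation}
for every $\sigma'>\mu(p)$, with $C=C(p,\sigma')$. The boundary term in \eqref{form} vanishes if
$p=0$. By the constraint on $\psi$ it also vanishes if the mobilities are equal. Hence
\begin{equation}\label{mu}
\mu(p)\le-1\qquad\text{if }p=0\ \text{ or }\ \beta_1=\beta_2=\beta_3.
\end{equation}

For equal tensions, the existence and uniqueness of triods in the next lemma is the theorem of
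\cite{SS}.

\begin{lemma}\label{lem:angles}
If $\beta_1=\beta_2=\beta_3=\beta$, every $p$ is admissible and $\Theta:\R^2\to\cA$ is a
diffeomorphism.
\end{lemma}

\begin{proof}
Suppose that two branches meet a second time. Then they bound a region $D$ with two corners, of
interior angles $a_1,a_2\ge0$. With respect to the inner normal, the Gauss--Bonnet and divergence
theorems give
\[
a_1+a_2=\int_{\partial D}\kappa=\frac1{2\beta}\int_{\partial D}\la x,N\ra=-|D|/\beta,
\]
which is absurd. If two branches are asymptotic to the same ray, we close the region between them
by a short segment far out. In the limit we get the same contradiction, with $a_2=0$. So no
component of $\Theta(p)$ lies in $2\pi\mathbb Z$. As $\Theta(0)\in\cA$, continuity shows that
every $p$ is admissible.

Let $D\Theta(p)\dot p=0$. Then the three $\dot\omega^i$ have a common value $c$. Subtracting the
rotation about the origin with speed $c$, we get a variation through expanding triods with
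$\dot\omega^i=0$. Write its normal part as $G_iw^i$. Then $w$ is a stationary solution of
\eqref{weq}. It grows polynomially by Lemma \ref{lem:branch}, and testing with cut-off functions
gives $w\in\cV$. By \eqref{mu}, $w=0$. So the junction does not move, and its tangents rotate with
the speed $-c=B^i(Gw)=0$. Hence $\dot p=0$, and $\Theta$ is a local diffeomorphism.

Let $\theta_*=\frac12\min\theta_i$. For $p\ne0$, at least two initial tangents make an angle of at
least $\theta_*$ with $-p$. Along such a branch $|x|\ge|p|\sin\theta_*$, because $|\eta|$ increases
while $\xi<0$ and $|x|$ increases afterwards. Its polar angle therefore changes by at most
\[
\int|\eta|\,|x|^{-2}\,ds\le2\pi\beta\,(|p|\sin\theta_*)^{-2}.
\]
As $|p|\to\infty$, two of the asymptotic rays thus approach each other, and $\Theta(p)$ leaves
every compact subset of $\cA$. A proper local diffeomorphism from $\R^2$ to the convex set $\cA$
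is a diffeomorphism.
\end{proof}

\subsection{A Liouville theorem}

\begin{lemma}\label{lem:liouville}
Let $\sigma>\max\{\mu(p),-\frac12\}$. Let $u$ be a classical solution of $\LL u=0$ and
\eqref{constraint} on $\sqrt t\,E_p\times\R^{n-1}$, $0<t\le1$, with $|u|\le t^{1/2+\sigma}$. Then
$u=0$. The same is true on a static hyperplane.
\end{lemma}

\begin{proof}
On a hyperplane, $u$ is a bounded solution of the heat equation with zero initial values. On a
branch, $t^{1/2+\sigma}G$ is a supersolution of \eqref{ueq}. So is $1+\Lambda G$ for large
$\Lambda$, since $\beta\kappa^2\le\frac12\Lambda G$. The maximum principle for bounded solutions,
applied to each sheet separately on $[t_0,1]$, gives
\[
|u|\le t^{1/2+\sigma}G+t_0^{1/2+\sigma}(1+\Lambda G).
\]
Letting $t_0\to0$ we find $|w|\le t^\sigma$ for the solution $w$ of \eqref{weq}.

We convolve $w$ in $y$ with a Schwartz function whose Fourier transform has compact support. It
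suffices to show that all these convolutions vanish. So we may assume that $\Delta_yw$ is the
convolution of $w$ with a fixed $L^1$ function of $y$. For each $y$, the function $w$ is then a
bounded solution of the planar problem with a bounded source. Testing with cut-off functions
shows that it lies in $L^2_{\rm loc}((0,1];\cV)$, so it is the variational solution. Let
$\mu(p)<\sigma'<\sigma$ and $g(t)=t^{-\sigma'}\sup_y\|w(\cdot,y,t)\|_\cH$. Duhamel's formula in the
variable $\log t$ and \eqref{semigroup} give
\[
g(t)\le Cg(t_0)+C\int_{t_0}^tg(t')\,dt'.
\]
Since $g(t_0)\le Ct_0^{\sigma-\sigma'}\to0$, Gronwall's lemma yields $g=0$.
\end{proof}

\subsection{Estimates on approximate solutions}

Let $P$ be a compact set of admissible points. The \emph{models} are the isometric images of
$\sqrt t\,E_p\times\R^{n-1}$, $p\in P$, and the static degenerate partitions. A \emph{blow-up} of a
sequence $\bar\Om_m$ of evolving partitions on $(0,1]$ is a subsequence of
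\[
t_m^{-1/2}\bigl(\bar\Om_m(t_mt)-x_m\bigr),\qquad x_m\in\R^{n+1},\quad t_m\in(0,1].
\]
A sequence of smoothly evolving compact partitions is \emph{modelled on $P$} if every blow-up has
a subsequence which converges smoothly in $\R^{n+1}\times(0,1]$ to a model. For large $m$ the
geometry of $\bar\Om_m(t)$ is then uniformly bounded at the scale $\sqrt t$, up to any given
order. So we can use \eqref{graph} with one function $\chi$, and we obtain operators $\cF_m$ and
$\LL_m$.

Fix $\alpha\in(0,1)$. For $t_0\in(0,1]$ we dilate space-time parabolically so that $[t_0/2,t_0]$
becomes $[1/2,1]$. Let $|\cdot|_{l+\alpha;t_0}$ be the $C^{l+\alpha,(l+\alpha)/2}$ norm on the
dilated sheets or junction, the values of the function being left unchanged. We set
\[
\|u\|_{\cX_\sigma}=\sup_{t_0}t_0^{-1/2-\sigma}|u|_{2+\alpha;t_0},\qquad
\|(f,b)\|_{\cY_\sigma}=\sup_{t_0}t_0^{-\sigma}
\bigl(t_0^{1/2}|f|_{\alpha;t_0}+|b|_{1+\alpha;t_0}\bigr).
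\]
Elements of $\cX_\sigma$ are required to satisfy \eqref{constraint} on the junction. For
$\sigma=0$ both norms are scale invariant.

After the dilation, $\cF_m(u)$ is a smooth function of $u$ and its derivatives, with uniform
bounds. Hence $\cQ_m(u)=\cF_m(u)-\cF_m(0)-\LL_mu$ satisfies
\begin{equation}\label{quad}
\|\cQ_m(u)-\cQ_m(\tilde u)\|_{\cY_\sigma}
\le C\bigl(\|u\|_{\cX_0}+\|\tilde u\|_{\cX_0}\bigr)\|u-\tilde u\|_{\cX_\sigma}
\end{equation}
for $u,\tilde u$ small in $\cX_0$. This estimate holds on each interval $[t_0/2,t_0]$ separately.

\begin{theo}\label{thm:linear}
Let $\bar\Om_m$ be modelled on $P$, and let $\sigma>\max\{\mu(p),-\frac12\}$ for all $p\in P$. For
large $m$ the operator $\LL_m:\cX_\sigma\to\cY_\sigma$ is invertible, and the norm of its inverse
is bounded independently of $m$.
\end{theo}

\begin{proof}
The principal parts of \eqref{constraint}, \eqref{Lint} and \eqref{Lbd} are those of \cite{DGK},
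with the positive weights $\bar\gamma_i$. They fulfill the Lopatinskii--Shapiro condition
\cite[Lemma 4.2]{DGK}. We use two consequences, see \cite[Theorems 4.9 and 4.11]{Sol} and, for the
localization on clusters, \cite[Section 4]{DGK}. First, the local Schauder estimates hold. Second,
on a compact time interval, H\"older data which vanish near the initial time have a solution of
class $C^{2+\alpha,1+\alpha/2}$ which vanishes there too.

The Schauder estimates on the intervals $[t_0/4,t_0]$ give
\[
\|u\|_{\cX_\sigma}\le C\|\LL_mu\|_{\cY_\sigma}+C\sup t^{-1/2-\sigma}|u|.
\]
We claim that the last term can be omitted for large $m$. Otherwise there are, along a
subsequence, functions with $\|u_m\|_{\cX_\sigma}=1$ and $\|\LL_mu_m\|_{\cY_\sigma}\to0$, and points
with $|u_m(x_m,t_m)|\ge c\,t_m^{1/2+\sigma}$. We blow up at these points. The functions
$t_m^{-1/2-\sigma}u_m$ subconverge locally in $C^{2,1}$ to a non-zero solution of $\LL u=0$ on a
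model, with $|u|\le t^{1/2+\sigma}$. This contradicts Lemma \ref{lem:liouville}.

To solve $\LL_mu=(f,b)$, multiply the data by $\zeta(t/t_0)$, where $\zeta=0$ on $[0,1]$ and
$\zeta=1$ on $[2,\infty)$. The resulting solutions vanish for small $t$, so they lie in
$\cX_\sigma$. They are bounded there independently of $t_0$, and we let $t_0\to0$.
\end{proof}

\section{Local existence and uniqueness}\label{sec:exist}

In this section we assume one of the following.
\begin{itemize}
\item[(I)] The mobilities are arbitrary and $K=\{\theta\}$.
\item[(II)] The mobilities are equal and $K$ is any compact subset of $\cA$.
\end{itemize}
All constants may depend on $n$, the $\gamma_i$, the $\beta_i$ and $K$.

\begin{theo}\label{thm:exist}
There is $M_0$ such that for every $\delta>0$ there is $\eps>0$ with the following property. Every
compact $(\eps,R,K)$-flat partition is the initial datum of a solution of \eqref{flow} on
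$(0,\eps R^2]$ which satisfies {\rm(R$_{M_0}$)} and {\rm(T$_\delta$)}.
\end{theo}

\begin{theo}\label{thm:stable}
For all $M>0$ and $q\in(0,1)$ there are $\eps,\delta,C>0$ with the following property. Let $\Om$
and $\tilde\Om$ be solutions on $(0,T]$, $T\le\eps R^2$, with compact $(\eps,R,K)$-flat initial
data. Suppose that both satisfy {\rm(R$_M$)}, and in case {\rm(II)} also {\rm(T$_\delta$)}. Then,
with $d_0=d(\Om_0,\tilde\Om_0)$,
\begin{equation}\label{holder}
d\bigl(\Om(t),\tilde\Om(t)\bigr)\le d_0+C\,d_0^{\,q}\,t^{(1-q)/2}\qquad\text{for }0<t\le T.
\end{equation}
In particular, the solutions coincide if their initial data do.
\end{theo}

Put $P=\{0\}$ in case (I) and $P=\Theta^{-1}(K)$ in case (II). By Lemma \ref{lem:angles} and
\eqref{mu}, $P$ is a compact set of admissible points on which $\mu\le-1$. Each $W\in\cW_K$ is the
initial datum of exactly one model $\cM[W]$. The map $\cM$ commutes with translations and
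parabolic dilations. By Lemma \ref{lem:branch} we have $d(\cM[W](t),W)\le C\sqrt t$, and
\begin{equation}\label{Mcont}
W_m\to W\quad\Longrightarrow\quad\cM[W_m]\to\cM[W]\ \text{ smoothly for }t>0.
\end{equation}
This includes the case in which the spines escape to infinity.

\subsection{Existence}

\begin{lemma}\label{lem:glue}
Let $\eps_m\to0$, and let $\Om_{0,m}$ be compact and $(\eps_m,\eps_m^{-1/2},K)$-flat. For large $m$
there are evolving partitions $\bar\Om_m$ on $(0,1]$ which form a sequence modelled on $P$ and
satisfy $d(\bar\Om_m(t),\Om_{0,m})\le C\sqrt t$.
\end{lemma}

\begin{proof}
Let $a=(x_a,t_a)$ run through the points with $t_a\in\{1,\frac12,\frac14,\dots\}$ and
$x_a\in\sqrt{t_a}\,\mathbb Z^{n+1}$, and put
\[
Q_a(\rho)=\{(x,t)\mid|x-x_a|_\infty<\rho\sqrt{t_a},\ |\log_2(t/t_a)|<\rho\}.
\]
The boxes $Q_a(1)$ cover $\R^{n+1}\times(0,2)$. We split the indices into $J=J(n)$ classes, within
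each of which the boxes $Q_a(4)$ are disjoint. Let $U_l(\rho)$ be the union of the $Q_a(\rho)$ of
the first $l$ classes. Choose $W_{a,m}\in\cW_K$ by Definition \ref{def:flat} for the ball of radius
$(t_a/\eps_m)^{1/2}$ about $x_a$.

Consider a blow-up along which the initial data converge to some $W\in\cW_K$. By Lemma
\ref{lem:flat}, every blow-up has such a subsequence. If the rescaled points $a_m$ stay in a
compact subset of $\{t>0\}$, the same lemma shows that the rescaled $W_{a_m,m}$ converge to $W$.
By \eqref{Mcont},
\begin{equation}\label{consistent}
\text{the rescaled flows }\cM[W_{a_m,m}]\text{ converge smoothly to }\cM[W].
\end{equation}
Call a sequence of evolving partitions $Z_m$, defined in $U_l(\rho)$, \emph{good} if the following
holds for every such blow-up and every $\rho'<\rho$: within the rescaled set $U_l(\rho')$, the
rescaled $Z_m$ are deformations of $\cM[W]$ which tend to zero in $C^\infty_{\rm loc}$. By
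\eqref{consistent}, setting $Z_m=\cM[W_{a,m}]$ in $Q_a(3)$ gives a good sequence in $U_1(3)$.

Let $Z_m$ be good in $U_l(\rho)$, where $2<\rho\le3$, and fix $2<\rho_3<\rho_2<\rho_1<\rho$. Choose
a cut-off function $\zeta$ with scale invariant bounds which equals $1$ on $U_l(\rho_2)$ and is
supported in $U_l(\rho_1)$. Let $a$ belong to the class $l+1$. In $Q_a(3)\cap U_l(\rho_1)$ we use
Lemma \ref{lem:graph}, with a collar that is thin compared with $\rho-\rho_1$, to write $Z_m$ as a
deformation $\mathrm{id}+h_{a,m}$ of $\cM[W_{a,m}]$. This is possible for large $m$, and every scale
invariant norm of $h_{a,m}$ tends to zero uniformly in $a$. Indeed, otherwise a blow-up at suitable
points $a_m$ would contradict \eqref{consistent} or goodness.

In $Q_a(\rho_3)$ we now take the deformation $\mathrm{id}+\zeta h_{a,m}$ of $\cM[W_{a,m}]$, and in
$U_l(\rho_3)$ we keep $Z_m$. For large $m$ the two definitions agree on the overlap. By
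\eqref{consistent} and the smallness of $h_{a,m}$, the result is good in $U_{l+1}(\rho_3)$.

After finitely many steps we have a good sequence $\bar\Om_m$ on all of $\R^{n+1}\times(0,1]$. If
the distance bound failed, a blow-up would contradict $d(\cM[W](1),W)\le C$. The bound implies that
the sheets are compact.
\end{proof}

The next lemma does not use (I) or (II). We will need it again in Section \ref{sec:non}.

\begin{lemma}\label{lem:correct}
In the situation of Theorem \ref{thm:linear}, let $\sigma\ge0$ and
$e_m:=\|\cF_m(0)\|_{\cY_\sigma}\to0$. Then for large $m$ there is $u_m$ with
$\|u_m\|_{\cX_\sigma}\le Ce_m$ whose graph is a solution on $(0,1]$. It satisfies {\rm(R$_{M_0}$)},
where $M_0$ depends only on the models, and {\rm(T$_{\delta_m}$)} with $\delta_m\to0$.
\end{lemma}

\begin{proof}
Since $\|\cdot\|_{\cX_0}\le\|\cdot\|_{\cX_\sigma}$, Theorem \ref{thm:linear} and \eqref{quad} show
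that
\[
u\mapsto-\LL_m^{-1}\bigl(\cF_m(0)+\cQ_m(u)\bigr)
\]
is a contraction of a ball of radius $Ce_m$ in $\cX_\sigma$. The fixed point solves $\cF_m(u_m)=0$.
The linearization at $u_m$ is a small perturbation of $\LL_m$, so difference quotients and the
Schauder estimates show that $u_m$ is smooth. In every ball of radius $\sqrt t$ the graph is a
deformation of a model which tends to zero in the scale invariant $C^2$ norm. So it is embedded,
and \eqref{federer} gives (R$_{M_0}$). The models satisfy (T$_0$), which gives the last claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
Take $M_0$ from Lemma \ref{lem:correct}. If the theorem fails for some $\delta$, there are
counterexamples $\Om_{0,m}$ with $\eps_m\to0$. We scale them so that $\eps_mR_m^2=1$ and apply Lemma
\ref{lem:glue}. The models solve \eqref{flow}, so $\|\cF_m(0)\|_{\cY_0}\to0$ by a blow-up. For large
$m$, Lemma \ref{lem:correct} with $\sigma=0$ gives a solution with (R$_{M_0}$) and (T$_\delta$). It
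lies within $C\sqrt t$ of $\Om_{0,m}$, a contradiction.
\end{proof}

\subsection{Uniqueness and continuous dependence}

The constant $M$ is not small, so a second solution is not a priori a small graph over the first.
That it is one follows from a rigidity statement.

\begin{lemma}\label{lem:rigid}
Let $\Om_m$ be solutions on $(0,1]$ with {\rm(R$_M$)} whose initial data converge to $W\in\cW_K$.
In case {\rm(II)} assume also {\rm(T$_{\delta_m}$)} with $\delta_m\to0$. Then $\Om_m\to\cM[W]$
smoothly.
\end{lemma}

\begin{proof}
Let $\G^i(t)$ be the sheets of a subsequential limit as in Lemma \ref{lem:compact}. By
\eqref{speed}, $\G^i(t)$ has Hausdorff distance at most $C\sqrt t$ from the $i$th face of $W$.

\smallskip\noindent\emph{Step 1: Away from the spine.}
Consider a component of $\G^i(t)$ without boundary. Compare it with large shrinking spheres from
time $t_0$ on, and let $t_0\to0$. It follows that the component lies in the hyperplane containing
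the face, hence equals it. This proves the lemma for degenerate $W$.

Now let $W$ be a wedge partition with spine $S$ and normals $N^i_W$. By the above, every component
of a sheet has a boundary. The junction lies within $C\sqrt t$ of $S$, because it is close to all
three faces. Blow-ups of the limit flow at points of $\G^i(t)$ with $\dist(x,S)/\sqrt t\to\infty$
converge to hyperplanes, by Lemma \ref{lem:compact} and the argument just given. So for large $L$,
in the region $\dist(x,S)\ge L\sqrt t$, each sheet is a single graph over its face, and
\begin{equation}\label{far}
\sup\{|N^i-N^i_W|\mid\dist(x,S)\ge L\sqrt t\,\}\to0\qquad\text{as }L\to\infty.
\end{equation}
The sign of the normal is correct because \eqref{speed} also controls the phases.

\smallskip\noindent\emph{Step 2: Case {\rm(I)}.}
Here $\sum\gamma_iN^i_W=0$. We use the relative energy of \cite{FHLS} with the constant calibration
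$N^i_W$ and the weight $\varphi=e^{-\sqrt{1+|x|^2}}$,
\[
\mathcal E(t)=\sum_i\gamma_i\int_{\G^i(t)}\bigl(1-\la N^i,N^i_W\ra\bigr)\varphi.
\]
By (R$_M$), a sheet has area at most $Ct^{n/2}$ in each ball of radius $\sqrt t$. So the region
$\dist(x,S)\le L\sqrt t$ contributes at most $C(L)\sqrt t$, and \eqref{far} gives
$\mathcal E(t)\to0$ as $t\to0$. Let $v$ be the normal velocity of the junction. For a vector field
$Y$ the transport theorem gives
\begin{align*}
\frac d{dt}\int_\G\varphi&=\int_\G V\bigl(\la N,\nabla\varphi\ra-H\varphi\bigr)
-\int_\Sigma\varphi\la v,\tau\ra,\\
\frac d{dt}\int_\G\la Y,N\ra&=\int_\G V\operatorname{div}Y+\int_\Sigma Y\wedge v.
\end{align*}
The wedge product is taken in the normal plane of $\Sigma$, oriented by $(\tau^i,N^i)$, and this
orientation does not depend on $i$. We take $Y=\varphi N^i_W$ and sum with the weights $\gamma_i$.
The boundary terms cancel. Since $|\nabla\varphi|\le\varphi$ and
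$|N^i-N^i_W|^2=2(1-\la N^i,N^i_W\ra)$, we obtain
\[
\mathcal E'=\sum_i\gamma_i\int_{\G^i}
\Bigl(-\frac{|V^i|^2}{\beta_i}\varphi+V^i\la N^i-N^i_W,\nabla\varphi\ra\Bigr)\le C\mathcal E.
\]
Hence $\mathcal E=0$. The sheets are flat and static, so they are the faces of $W$.

\smallskip\noindent\emph{Step 3: Reduction to the plane in case {\rm(II)}.}
We rescale time so that $\beta_i=1$. The limit satisfies (T$_0$), so the normals are constant along
each component of $\Sigma(t)$. Such a component is an affine $(n-1)$-plane. It is parallel to $S$,
since its distance from $S$ is bounded. For a vector $e$ parallel to $S$, the function
$u=\la N^i,e\ra$ solves $D_tu=\Delta u+|A^i|^2u$. On $\Sigma(t)$ it satisfies
\[
u=0,\qquad\partial_\tau u=\la D_\tau N^i,e\ra=\la D_eN^i,\tau\ra=0.
\]
Its extension by zero across the boundary, in local coordinates, is again a solution. A solution
of a linear second order parabolic equation with smooth coefficients which vanishes on an open set
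vanishes on every component of a time slice that meets this set \cite{SaSc}. Thus $u\equiv0$, and
the flow is the product of $S$ with a flow of planar networks.

These networks have finitely many junctions, and one unbounded edge for each $i$. All other edges
lie in $B_{L\sqrt t}(0)$. Different sheets do not cross, being limits of disjoint sheets. If they
touched, the strong maximum principle would make two edges coincide up to a junction, against the
angle condition. So the networks are embedded.

\smallskip\noindent\emph{Step 4: The network is a triod.}
Consider a connected component with $\nu\ge1$ junctions, $e\le3$ unbounded edges and $F$ bounded
faces. Euler's formula gives $2F=\nu-e+2$. Give a corner of angle $\theta_k$ the weight
$\pi-\theta_k$, so that each junction has total weight $\pi$. By the law of von Neumann and Mullins
\cite{Mul}, which is the Gauss--Bonnet theorem, the area of a bounded face changes at the constant
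rate $-2\pi$ plus the weights of its corners. This area is positive and at most $Ct$, so the rate
is positive.

Suppose that $F\ge1$, and let $U\ge0$ be the weight of the corners of the unbounded faces. Then
$2\pi F<\pi\nu-U$, that is, $U<(e-2)\pi$. This forces $e=3$ and $U<\pi$. But then the three
unbounded edges belong to three different sheets, so corners of all three types are adjacent to
them, and $U\ge\pi$. Hence $F=0$, which gives $e=3$ and $\nu=1$.

\smallskip\noindent\emph{Step 5: The triod is self-similar.}
We use a quantity from Lagrangian mean curvature flow \cite{Nev}, which was applied to networks in
\cite{INS}. For $r\ge L\sqrt t$, an edge is the graph over its ray of a solution of
$z_t=z_{rr}/(1+z_r^2)$ with $|z|\le C\sqrt t$. The function $Ce^L\sqrt t\,e^{-r/\sqrt t}$ is a
supersolution there if $L\ge1$. So $z$ and, by interior estimates, its derivatives decay
exponentially in $r/\sqrt t$. With $\phi,\omega,\kappa,\xi,\eta$ as in Section \ref{sec:lin}, we can
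therefore define on each edge
\[
f=2t(\phi-\omega)+\int_s^\infty\eta\,ds,\qquad f_s=2t\kappa-\eta,\qquad|f|\le Ct.
\]
Under $V=\kappa$ we have $D_t\phi=\kappa_s$ and $D_t(\eta\,ds)=(2\kappa-(\kappa\xi)_s)\,ds$. Hence
\[
D_tf=2t\kappa_s+\kappa\xi=f_{ss}.
\]
Let $p(t)$ be the junction, with velocity $\dot p=\ell\tau+\kappa N$. Along $p(t)$,
\[
\frac{df}{dt}=f_{ss}+\ell f_s=2t(\kappa_s+\ell\kappa)+\kappa\xi-\ell\eta
=2t\frac{d\phi}{dt}+p\wedge\dot p.
\]
This is the same for the three edges. As $f\to0$ for $t\to0$, we get $f^1=f^2=f^3$ at the junction.
There we also have $\sum\gamma_if^i_s=\sum\gamma_i\la2t\dot p-p,N^i\ra=0$.

The function $f$ vanishes at $t=0$ and at infinity. The strong maximum principle excludes a positive
maximum or a negative minimum inside an edge, and Hopf's lemma excludes it at the junction. So
$f=0$ and $2t\kappa=\eta$. Each time slice, divided by $\sqrt t$, is thus congruent to some $E_p$
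and asymptotic to $W$. By Lemma \ref{lem:angles} the flow is $\cM[W]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
Suppose that \eqref{holder} fails for solutions $\Om_m,\tilde\Om_m$ with $\eps=\delta=1/m$ and
$C=m$. We scale so that $T=1$. Let $d_m$ be the distance of the initial data. If it is zero, we
replace it by a positive number so small that \eqref{holder} still fails. Put $T_m=md_m^2$.

By Lemmas \ref{lem:flat} and \ref{lem:rigid}, both sequences are modelled on $P$. Along a blow-up
with $t_m\ge T_m$ the two initial data have the same limit, and hence so do the two solutions. By
Lemma \ref{lem:graph}, $\tilde\Om_m$ is therefore the graph of a function $u_m$ over $\Om_m$ on the
intervals $[t_0/2,t_0]$ with $T_m\le t_0\le1$, and $t_0^{-1/2}|u_m|_{2+\alpha;t_0}\to0$ uniformly in
these $t_0$.

Let $\zeta_m(t)=\zeta(t/T_m)$, with $\zeta$ as in the proof of Theorem \ref{thm:linear}, and let
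$\sigma=-q/2$. Since $\cF_m(0)=\cF_m(u_m)=0$,
\[
\LL_m(\zeta_mu_m)=-\zeta_m\cQ_m(u_m)+(\zeta_m'u_m,0).
\]
The intervals with $t_0\le4T_m$ contribute at most $CT_m^{-\sigma}$ to the $\cY_\sigma$ norm of the
right side. On the other intervals $\zeta_m=1$, and we use \eqref{quad}. Theorem \ref{thm:linear}
gives
\[
\|\zeta_mu_m\|_{\cX_\sigma}\le o(1)\|\zeta_mu_m\|_{\cX_\sigma}+CT_m^{q/2}.
\]
Hence $d(\Om_m(t),\tilde\Om_m(t))\le CT_m^{q/2}t^{(1-q)/2}$ for $t\ge2T_m$. For $t\le2T_m$,
\eqref{speed} bounds the distance by $d_m+C\sqrt t\le d_m+CT_m^{q/2}t^{(1-q)/2}$. So \eqref{holder}
holds with the constant $Cm^{q/2}$, which is less than $m$ for large $m$. This is a contradiction.
\end{proof}

For $C^1$ data no smallness constant remains in the statement.

\begin{cor}\label{cor:C1}
Let $\Om_0$ be a compact $C^1$ partition.
\begin{itemize}
\item[(i)] If $\Om_0$ has the angles $\theta$, then for all mobilities it is the initial datum of a
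local solution which satisfies {\rm(R$_M$)} for some $M$.
\item[(ii)] If the mobilities are equal, then for all angles it is the initial datum of a local
solution which satisfies {\rm(R$_M$)} for some $M$ and
\begin{equation}\label{little}
\sqrt t\,\sup\{|D_eN^i|\mid e\in T\Sigma(t),\ |e|\le1\}\to0\qquad\text{as }t\to0.
\end{equation}
\end{itemize}
In either case, two such solutions agree as long as both exist.
\end{cor}

\begin{proof}
Let $K$ be the set of angles of $\Om_0$. Theorems \ref{thm:exist} and \ref{thm:stable} apply with
arbitrarily small $\eps$ and $\delta$ on short time intervals. By Theorem \ref{thm:stable}, the
solutions obtained for different small $\delta$ agree initially, which gives \eqref{little}. The
same theorem shows that any two solutions as in the statement agree initially. If they agree up to
a time $t_0>0$, we restart at $t_0$ and apply case (I), using that their reaches are bounded below
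near $t_0$.
\end{proof}

\begin{remark}[Solutions which stay flat]\label{rem:flat}
There are $\eps_1,M_1>0$ such that a solution satisfies (R$_{M_1}$) whenever each $\Om(t)$ is
$(\eps_1,\sqrt t,\{\theta\})$-flat. In case (I) the solution of Theorem \ref{thm:exist} has this
property for small $\eps$, because at the scale $\sqrt t$ it is $C^2$-close to static models. It is
thus the only solution which stays flat, without any assumption on curvature.

To prove the claim we use the point selection of White \cite{Wh}. Let $\varrho(t)$ be the least of
the four reaches. Suppose that $\varrho(t_1)<\sqrt{t_1}/m$ for a solution which is flat with
$\eps_1=1/m$. Choose $t_*\in(t_1/2,t_1]$ at which $(t-t_1/2)\varrho(t)^{-2}$ is at least half its
supremum over this interval, and dilate so that $\varrho(t_*)=1$. Then $\varrho\ge\frac12$ on
$[t_*-m^2/8,t_*]$. Place the origin at a point $x$ where \eqref{federer} fails with $r=2$ at time
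$t_*$; necessarily $|z-x|<4$. By Lemmas \ref{lem:flat} and \ref{lem:compact}, the slices at time
$t_*$ subconverge smoothly to an element of $\cW_{\{\theta\}}$. Its faces and its spine are convex,
so the left side of \eqref{federer} is $o(1)|z-x|^2$. This is a contradiction.
\end{remark}

\begin{remark}[A continuation criterion]
Let a solution have the finite maximal existence time $T_{\max}$, and let $\eps$ be as in Theorem
\ref{thm:exist}, case (I). By that theorem and Corollary \ref{cor:C1}(i), $\Om(t)$ is not
$(\eps,R,\{\theta\})$-flat for any $R>\sqrt{(T_{\max}-t)/\eps}$. So for all mobilities, every
singularity is visible in the Hausdorff distance at or below the parabolic scale.
\end{remark}

\section{Non-uniqueness for unequal mobilities}\label{sec:non}

\begin{theo}\label{thm:nonunique}
Let $n\ge1$ and the surface tensions be arbitrary, and suppose that the mobilities are not all
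equal. Then there are a compact $C^\infty$ partition $\Om_0$, numbers $T,M>0$, and solutions $\Om_a$,
$0<a\le1$, on $(0,T]$ with initial datum $\Om_0$, all of which satisfy {\rm(R$_M$)} and
\eqref{little}. No two of them agree on any interval $(0,T']$.
\end{theo}

Hence the conclusion of Corollary \ref{cor:C1}(ii) holds for all data if and only if the mobilities
are equal. We label the sheets so that $\beta_1$ is the largest mobility, and consider the points
$p_r=(r,0)$, $r\ge0$. The first branch of $E_{p_r}$ is the ray $[r,\infty)\times\{0\}$.

\begin{lemma}\label{lem:unstable}
Every $p_r$ is admissible, and $\mu(p_r)=\frac14$ for some $r>0$. The eigenfunctions $w$ belonging
to eigenvalues with real part $\frac14$ are bounded and satisfy $w(0)\ne0$.
\end{lemma}

\begin{proof}
Let $r>0$. On the second branch $\eta<0$. So its polar angle increases from $0$, its tangent angle
decreases from $\theta_3<\pi$, and the two never coincide. The branch therefore stays in the upper
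half plane, and $0<\omega^2<\pi$. In the same way the third branch and its asymptotic ray lie in the
lower half plane. Thus $p_r$ is admissible.

\smallskip\noindent\emph{The eigenvalue equation.}
Let $\re z>0$. We claim that
\[
\beta_i(G_i\psi')'=zG_i\psi,\qquad\psi(0)=1,
\]
has a unique solution $\psi_i$ with $\psi_i,\psi_i'\in L^2(G_i\,ds)$, and that $|\psi_i|\le1$.
Uniqueness follows from the energy identity. For existence, solve on $[0,l]$ with $\psi(l)=0$. The
maximum principle for $|\psi|^2$ gives $|\psi|\le1$, and we let $l\to\infty$. Testing with cut-off
functions shows that every bounded solution has finite energy. By compactness, uniqueness and
Vitali's theorem,
\[
b_i(z):=-\psi_i'(0)=\int_0^\infty\Bigl(|\psi_i'|^2+\frac z{\beta_i}|\psi_i|^2\Bigr)G_i\,ds\ne0
\]
is continuous in $(r,z)$ and holomorphic in $z$.

An eigenfunction of $\cL_{p_r}$ with eigenvalue $z-1$ has the form $w^i=c_i\psi_i$. This proves the
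last claim of the lemma. Since $p_r\wedge v=rc_1$, the boundary conditions in \eqref{weq} read
\[
\sum_i\gamma_ic_i=0,\qquad b_ic_i=(b_1-d_i)c_1,\qquad\text{where }
d_i=\frac r2\Bigl(\frac1{\beta_i}-\frac1{\beta_1}\Bigr)\ge0.
\]
Hence $z-1$ is an eigenvalue if and only if
\[
D_r(z):=\sum_i\gamma_i\,\frac{b_1(z)-d_i}{b_i(z)}=0.
\]

\smallskip\noindent\emph{Instability for large $r$.}
For real $z>0$, the number $b_i(z)$ is the minimum of the above integral among functions with
$\psi(0)=1$. We claim that
\begin{equation}\label{bsize}
c/r\le b_i(1)\le C/r\qquad\text{for }r\ge1.
\end{equation}
The competitor $\psi=1$ gives $b_i(1)\le\beta_i^{-1}\int G_i$. For $i=1$ we have
$G_1\le e^{-rs/2\beta_1}$. For $i=2,3$, Lemma \ref{lem:branch} gives $\int G_i\le\pi/|\kappa^i(0)|$,
and $|\kappa^i(0)|\ge cr$. This proves the upper bound. Since $|x|\le r+s$, we have $G_i\ge c$ on
$[0,1/r]$. The lower bound follows from
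\[
1\le2r\int_0^{1/r}\psi^2+\frac2r\int_0^{1/r}(\psi')^2.
\]
One of the $d_i$ is a positive multiple of $r$. So \eqref{bsize} gives $D_r(1)\le C-cr^2<0$ for large
$r$. For fixed $r$ and real $z\to\infty$, the trace inequality gives $b_1(z)\to\infty$, so that
$D_r(z)>0$. Hence $D_r$ has a zero $z>1$, and $\mu(p_r)>0$.

We need slightly more. The bounds \eqref{bsize} hold for $b_i(2)$ as well, since
$b_i(1)\le b_i(2)\le2b_i(1)$. So $D_r(2)<0$, and in fact $\mu(p_r)>1$, for large $r$.

\smallskip\noindent\emph{Continuity.}
For an eigenfunction, $z\|w\|_\cH^2+\mathfrak q_{p_r}(w,w)=0$. If $\re z>0$, this gives
\[
|z|\,\|w\|^2+\|w'\|^2\le C|w(0)|^2\le\|w'\|^2+C'\|w\|^2.
\]
So the zeros of $D_r$ are bounded, locally uniformly in $r$. By Hurwitz's theorem,
$\max\{\mu(p_r),-\frac12\}$ is continuous in $r$. Since $\mu(p_0)\le-1$, it takes the value
$\frac14$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nonunique}]
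Fix $p=p_r$ as in Lemma \ref{lem:unstable}. Choose an eigenvalue $\lambda$ with $\re\lambda=\frac14$
and an eigenfunction $w$, taken real if $\lambda$ is real. Then $v=v(w(0))\in\mathbb C^2$ is not zero.

In the half plane $\{(\rho,z)\mid\rho\ge0\}$ we join $o=(1,0)$ to the axis $\rho=0$ by three smooth
embedded arcs which meet only at $o$. In $B_{1/2}(o)$ they are the asymptotic rays of $o+E_p$, and
near the axis they are segments orthogonal to it. The map $(x',z)\mapsto(|x'|,z)$, $x'\in\R^n$, pulls
the three resulting regions back to a compact $C^\infty$ partition $\Om_0$.

The function
\[
U^i(s,t)=\sqrt t\,G_i(s)\,\re\bigl(t^\lambda w^i(s)\bigr)
\]
solves $\LL U=0$ and \eqref{constraint} on $\sqrt t\,E_p$. Since
$\beta w'=-(1+\lambda)G^{-1}\int_s^\infty Gw$ is bounded, the differential equation shows that all
derivatives of $w$ grow at most polynomially. So every scale invariant norm of $U$ at time $t$ is
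$O(t^{1/4})$, with Gaussian decay in $s$. For small $t$ let $E^a(t)$ be the graph of $aU$ over
$\sqrt t\,E_p$. By \eqref{quad} it solves the planar problem up to an error which is $O(t^{1/2})$ in
the scale invariant norms, that is, bounded in $\cY_{1/2}$.

In $B_{1/2}(o)\setminus B_{1/4}(o)$ the curves $o+E^a(t)$ are graphs over the arcs, and all
derivatives of the graph functions are $O(e^{-c/t})$. We cut them off there, continue by the static
arcs, and pull back to $\R^{n+1}$. This gives evolving partitions $\bar\Om_a(t)$ with initial datum
$\Om_0$. The rotation does not change the angles. The cut-off, the rotation and the static part
contribute terms to $V^i-\beta_iH^i$ whose norms $|\cdot|_{\alpha;t_0}$ are bounded. Hence the error
of $\bar\Om_a$ on a short time interval is bounded in $\cY_{1/2}$, uniformly in $a$.

Let $T_m\to0$ and $a_m\in(0,1]$, and dilate $\bar\Om_{a_m}$ so that $(0,T_m]$ becomes $(0,1]$. The
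resulting sequence is modelled on $\{p\}$, and $\|\cF_m(0)\|_{\cY_{1/2}}\le CT_m^{1/2}$. Since
$\mu(p)<\frac12$, Lemma \ref{lem:correct} applies with $\sigma=\frac12$. As the sequences $T_m$ and
$a_m$ were arbitrary, there is $T>0$ such that for every $a$ we get a solution $\Om_a$ on $(0,T]$ with
(R$_{M_0}$). It is the graph over $\bar\Om_a$ of a function $u$ with $|u|_{2+\alpha;t}=O(t)$. In
particular it has the initial datum $\Om_0$ and satisfies \eqref{little}.

In the $(\rho,z)$ plane, the junction of $\Om_a(t)$ lies within $O(t)$ of the point
\[
o+\sqrt t\,p+a\sqrt t\,\re(t^\lambda v).
\]
Along a sequence $t\to0$ we have $\sqrt t\,|\re(t^\lambda v)|\ge c\,t^{3/4}$. So different values of
$a$ give different junctions at arbitrarily small times.
\end{proof}

\begin{remark}[Open questions]
For unequal mobilities and angles far from $\theta$ we have shown that uniqueness can fail. We do
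not know whether a smooth solution always exists in that case. For equal mobilities and $n\ge2$ we
do not know whether (T$_\delta$) can be omitted from Theorem \ref{thm:stable} when $K\ne\{\theta\}$.
\end{remark}

\end{document}
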